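# Positivity on buildings, unitary representations and property (T) for Kac–Moody groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unitary module over the Iwahori–Hecke algebra of a topological Kac–Moody group comes from a unitary representation of the group. The reason is a local-to-global principle for Hermitian forms on buildings of arbitrary type. For reductive $p$-adic groups, this principle gives a short proof of the Barbasch–Moy theorem and extends it to a unitarity criterion for all irreducible smooth representations. For a large class of diagrams, we also determine exactly the finite fields over which a Kac–Moody group has property (T).

**Contents**

Introduction

1. Ordering theorem: 1.A Heights; 1.B Ordering the vertices
2. Local-to-global theorem: 2.A Gluing; 2.B Hecke modules and kernels
3. Unitarity theorem: 3.A Gated families; 3.B Topological Kac–Moody groups; 3.C Reductive groups
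4. Property (T): 4.A Maps to hyperbolic spaces; 4.B The threshold

## Introduction

A Kac–Moody group $\Lambda$ over a finite field acts on a locally finite building. The closure $\overline\Lambda$ of its image is the associated topological Kac–Moody group. Rémy [Rém04] argued that these groups should be treated as generalized semisimple groups over local fields, and identified their Iwahori and pro-$p$ Sylow subgroups. Our first theorem carries this analogy into unitary representation theory (3.B).

**Theorem.** *Let $U$ be an Iwahori subgroup or a pro-$p$ Sylow subgroup of $\overline\Lambda$. Every unitary module over the Hecke algebra $\mathcal H(\overline\Lambda,U)$ is the space of $U$-fixed vectors of a unitary representation of $\overline\Lambda$. In particular, the part of the unitary dual with Iwahori-fixed vectors depends only on the Coxeter system and the thickness of the building.*

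The proof also applies to algebraic groups, where it works at every depth (3.C).

**Theorem.** *Let $G$ be a connected reductive group over a non-Archimedean local field, and let $I_n$, $n\ge0$, be the $n$-th congruence subgroup of an Iwahori subgroup. An irreducible smooth representation $V$ with $V^{I_n}\neq0$ is unitarizable if and only if the finite-dimensional $\mathcal H(G,I_n)$-module $V^{I_n}$ is unitarizable.*

The $I_n$ form a basis of neighbourhoods of the identity, so this criterion covers every irreducible smooth representation.

The third theorem concerns property (T) (4.B). Let $(m_{st})$ be the Coxeter matrix of $\Lambda$. Let $\lambda_1\ge\lambda_2$ be the two largest eigenvalues of the matrix with diagonal $0$ and off-diagonal entries $2\cos(\pi/m_{st})$.

**Theorem.** *Let $\Lambda$ be split over $\mathbf F_q$, with all $m_{st}$ finite. Assume that $\lambda_2<\sqrt q+1/\sqrt q$. Then $\overline\Lambda$ has property (T) if and only if*
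$$\lambda_1<\sqrt q+1/\sqrt q .$$

The assumption on $\lambda_2$ holds for every $q$ when the diagram is of hyperbolic type. It also holds for the complete graph on $n\ge4$ vertices with simple edges, for which property (T) holds exactly when $q\ge(n-1)^2-2$.

The model for the first two theorems is the following. Borel [Bor76] showed that representations of a $p$-adic group generated by Iwahori-fixed vectors correspond to modules over the Iwahori–Hecke algebra. Unitary representations clearly give unitary modules. The converse was proved for split groups by Barbasch and Moy [BM89, BM93], and extended to many other Hecke algebras by Barbasch and Ciubotaru [BC13]. These proofs use the classification of the simple modules and the deformation of signatures to tempered representations. No such classification is available for non-affine Coxeter groups.

The converse is not a formal fact. It fails for the spherical Hecke algebra of $\mathrm{SL}_2(\mathbf Q_p)$, which is a polynomial ring in one self-adjoint variable: every real number defines a unitary character of it, and only a bounded set of these come from unitary representations.

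As for the third theorem, Dymara and Januszkiewicz [DJ02] proved property (T) when all $m_{st}$ are finite and $q$ is very large. The angle criteria of Ershov and Jaikin-Zapirain [EJ10] and of Kassabov [Kas11] lowered the bound, and the "if" part above is an application of them. The "only if" part is our contribution. It shows that the angle criterion is sharp for these groups.

The three theorems have a common source. Suppose that a subspace of a Hermitian space is attached to each chamber of a building, and that the form is compatible with projections onto residues. We show that positivity on the spherical residues implies positivity on the whole building. The proof adds the residues of corank one in turn, in an order such that the part already built projects into itself at every step.

Some ingredients have precedents. The compatibility with projections is an identity between idempotents used by Schneider and Stuhler [SS97] and by Meyer and Solleveld [MS10]. The gluing step is a form of Bożejko's Markov product of kernels [Boż89]. Kernels that are multiplicative along reduced words were studied on Coxeter groups by Bożejko and Speicher [BS94]. To our knowledge, the ordering theorem and the resulting positivity on arbitrary buildings are new.

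Section 1 constructs the ordering, and Section 2 proves the local-to-global theorem. No group acts in these two sections. Section 3 treats unitary representations, and Section 4 treats property (T).

We use the following conventions. A building is a set $X$ of chambers with a Weyl distance $\delta$, of type $(W,S)$ with $S$ finite [AB08, Ch. 5]. A chamber $c$ lies *between* $x$ and $d$ if it is on a minimal gallery from $x$ to $d$. In that case $\delta(x,d)=\delta(x,c)\delta(c,d)$ and the lengths add. If $R$ is a residue of type $J$, then $c=\mathrm{proj}_R\,d$ lies between $x$ and $d$ for every $x\in R$, and $\delta(c,d)$ is the shortest element of $W_J\delta(c,d)$.

Hermitian forms are antilinear in the first variable and may be degenerate. *Positive* means positive semidefinite. The *index* of a form is the supremum of the dimensions of its negative definite subspaces. A *unitary module* is a unital $*$-representation on a Hilbert space.

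## 1. Ordering theorem

We attach a height to the residues of corank one, and show that ordering them by height is compatible with projections.

### 1.A Heights

**1.A.1.** Let $E$ be the real vector space with basis $(\alpha_s,\omega_s)_{s\in S}$. Define linear forms $\alpha_s^\vee$ by
$$\alpha_s^\vee(\alpha_t)=-2\cos(\pi/m_{st}),\qquad \alpha_s^\vee(\omega_s)=1,\qquad \alpha_s^\vee(\omega_t)=0\quad(t\ne s).$$
The group $W$ acts on $E$ by $s\cdot y=y-\alpha_s^\vee(y)\alpha_s$. The span of the $\alpha_s$ and the span of the $\alpha_s^\vee$ are both copies of the geometric representation. For $j\in S$, write $W_{(j)}=W_{S\setminus\{j\}}$. We use the following standard facts [Bou68, V.4].

- If $\ell(ws)<\ell(w)$, then $-w\alpha_s$ is a non-negative combination of the $\alpha_t$.
- If $\ell(sw)>\ell(w)$, then $\alpha_s^\vee\circ w$ is a non-negative combination of the $\alpha_t^\vee$. In particular $\alpha_s^\vee(w\omega_j)\ge0$ for all $j$.
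- The stabilizer of $\omega_j$ is $W_{(j)}$.

Moreover, every non-zero coefficient of a positive root is at least $1$ [Bri98]. Indeed, a non-simple positive root is obtained from a lower one by a simple reflection which increases one coefficient. If that coefficient was zero, its new value is a combination of the other coefficients with weights $2\cos(\pi/m_{st})$, and each weight is $0$ or at least $1$.

Let $\mathrm{ht}$ be the linear form on the span of the $\alpha_s$ with $\mathrm{ht}(\alpha_s)=1$.

**Lemma.** *The vector $\omega_j-w\omega_j$ is a non-negative combination of the $\alpha_s$. Its height is at least the length of the shortest element of $wW_{(j)}$.*

*Proof.* We may assume that $w\ne1$ is shortest in its coset. Write $w=sw'$ with $\ell(w')<\ell(w)$. Then $w'$ is shortest in its own coset, and
$$w'\omega_j-w\omega_j=\alpha_s^\vee(w'\omega_j)\,\alpha_s .$$
This vector is non-zero, since the two cosets differ. The scalar is the coefficient of $\alpha_j^\vee$ in the positive root $\alpha_s^\vee\circ w'$, so it is at least $1$. We conclude by induction on $\ell(w)$. $\square$

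**1.A.2.** Let $X$ be a building of type $(W,S)$, and fix a chamber $o$. For $j\in S$ and $c\in X$, put
$$\eta_j(c)=\mathrm{ht}\bigl(\omega_j-\delta(o,c)\,\omega_j\bigr)\ \ge 0 .$$
The function $\eta_j$ is constant on each residue of type $S\setminus\{j\}$.

**Lemma.** *Let $c,d$ be chambers and let $u=\delta(c,d)$. Then*
$$\eta_j(d)\ \ge\ \mathrm{ht}(\omega_j-u\omega_j)+\sum_{k\in S}\eta_k(c)\,\alpha_k^\vee(u\omega_j).$$

*Proof.* Choose a minimal gallery $c=c_0,\dots,c_r=d$, of type $(s_1,\dots,s_r)$. Put
$$w_l=\delta(o,c_l),\qquad u_l=s_{l+1}\cdots s_r,\qquad y_l=w_lu_l\omega_j .$$
If $w_l=w_{l-1}s_l$, then $y_l=y_{l-1}$. Otherwise, the building axioms give $w_l=w_{l-1}$ and $\ell(w_ls_l)<\ell(w_l)$. In that case
$$y_{l-1}-y_l=-\alpha_{s_l}^\vee(u_l\omega_j)\;w_l\alpha_{s_l}.$$
This vector has non-negative height, because $\ell(s_lu_l)>\ell(u_l)$. Therefore
$$\eta_j(d)=\mathrm{ht}(\omega_j-y_r)\ \ge\ \mathrm{ht}(\omega_j-y_0)=\mathrm{ht}(\omega_j-u\omega_j)+\mathrm{ht}(u\omega_j-w_0u\omega_j).$$
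The linear form $y\mapsto\mathrm{ht}(y-w_0y)$ vanishes on the common kernel of the $\alpha_k^\vee$, and its value at $\omega_k$ is $\eta_k(c)$. Hence it equals $\sum_k\eta_k(c)\alpha_k^\vee$. $\square$

### 1.B Ordering the vertices

Assume that $W$ is infinite. Then the symmetric matrix $(\alpha_s^\vee(\alpha_t))$ is not positive definite. Its off-diagonal entries are non-positive, so by the Perron–Frobenius theorem its least eigenvalue has an eigenvector $(\nu_s)$ with non-negative entries. The linear form $\nu=\sum_s\nu_s\alpha_s^\vee$ satisfies $\nu(\alpha_t)\le0$ for all $t$. Lemma 1.A.1 then gives
$$\nu(u\omega_j)\ \ge\ \nu(\omega_j)=\nu_j\qquad(u\in W,\ j\in S).\tag{1}$$

**Definition.** *A* vertex *is a residue $R$ of type $S\setminus\{j\}$ with $\nu_j>0$. Its* height *is $h(R)=\eta_j(c)/\nu_j$, for any $c\in R$.*

The vertices cover $X$. By Lemma 1.A.1, the function $h$ takes finitely many values below any bound. So we can choose a well-ordering of the vertices for which $h$ is non-decreasing. Let $\Sigma_R$ be the union of the vertices that strictly precede $R$.

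**Theorem.** *For every vertex $R$ we have $\mathrm{proj}_R(\Sigma_R)\subset\Sigma_R$.*

*Proof.* Let $R$ have type $S\setminus\{i\}$ and height $t$. Let $d$ lie in an earlier vertex $R'$, of type $S\setminus\{j\}$. Put $c=\mathrm{proj}_R\,d$ and $u=\delta(c,d)$.

If $c$ lies in a vertex of height less than $t$, then $c\in\Sigma_R$. Otherwise $\eta_k(c)\ge t\nu_k$ for all $k\in S$, with equality for $k=i$. For $k\neq i$ we have $\alpha_k^\vee(u\omega_j)\ge0$, because $u$ is shortest in $W_{(i)}u$. Lemma 1.A.2 and (1) now give
$$t\nu_j\ \ge\ \eta_j(d)\ \ge\ \mathrm{ht}(\omega_j-u\omega_j)+t\,\nu(u\omega_j)\ \ge\ \mathrm{ht}(\omega_j-u\omega_j)+t\nu_j .$$
Hence $u\in W_{(j)}$ by Lemma 1.A.1. This means that $c\in R'\subset\Sigma_R$. $\square$

**Remark.** For a tree, the ordering proceeds outwards from the edge $o$. In general, the theorem does not say that $\Sigma_R$ is convex. It controls only the projection onto the next vertex, which is all that we need.

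## 2. Local-to-global theorem

We use the ordering to compute the index of a Hermitian form from its restrictions to spherical residues.

### 2.A Gluing

**2.A.1.** Let $V$ be a complex vector space with a Hermitian form, and let $(V_c)_{c\in X}$ be a family of subspaces. For $\Sigma\subset X$, put $V_\Sigma=\sum_{c\in\Sigma}V_c$.

**Definition.** *The family is* Markov *if, for all chambers $c,d$ and all $a\in V_d$, there is $a'\in V_c$ with the following property: $a-a'$ is orthogonal to $V_x$ whenever $c$ lies between $x$ and $d$.*

**Lemma.** *Let $(V_c)$ be a Markov family in which every $V_c$ has the same finite index $k$. Let $R$ be a residue, and let $\Sigma$ be a non-empty set of chambers with $\mathrm{proj}_R(\Sigma)\subset\Sigma$. If $V_\Sigma$ and $V_R$ have index $k$, then so does $V_{\Sigma\cup R}$.*

*Proof.* Let $Y$ be the space of vectors of $V_\Sigma$ that are orthogonal to $V_R$. Take $d\in\Sigma$ and $a\in V_d$, and put $c=\mathrm{proj}_R\,d$. Then $c\in\Sigma\cap R$, and the Markov property gives $a'\in V_c$ with $a-a'\in Y$. Hence
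$$V_{\Sigma\cup R}=Y+V_R .$$

For any such $c$, the space $V_c\subset V_\Sigma\cap V_R$ contains a negative definite subspace of dimension $k$, and this subspace is orthogonal to $Y$. Since $V_\Sigma$ has index $k$, the form is positive on $Y$. Adding a positive subspace orthogonal to $V_R$ does not change the index. $\square$

**2.A.2.** In the next statement, single chambers count as spherical residues.

**Theorem.** *Let $(V_c)$ be a Markov family on a building $X$, and let $k\ge0$ be an integer. If $V_R$ has index $k$ for every spherical residue $R$, then $V_X$ has index $k$.*

*Proof.* We use induction on $|S|$. If $W$ is finite, then $X$ is itself a spherical residue.

Assume that $W$ is infinite, and order the vertices as in 1.B. Each vertex $R$ is a building of smaller rank, so $V_R$ has index $k$. We claim that $V_{\Sigma_R\cup R}$ has index $k$ for every $R$. This is clear for the first vertex.

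Suppose that the claim holds for all vertices before $R$. Every finite-dimensional subspace of $V_{\Sigma_R}$ lies in $V_{\Sigma_{R'}\cup R'}$ for some earlier $R'$. Hence $V_{\Sigma_R}$ has index $k$. Theorem 1.B and Lemma 2.A.1 then prove the claim for $R$.

Finally, every finite-dimensional subspace of $V_X$ lies in some $V_{\Sigma_R\cup R}$. $\square$

### 2.B Hecke modules and kernels

Assume that every panel of type $s$ has $q_s+1<\infty$ chambers. The Iwahori–Hecke algebra $\mathcal H$ has a basis $(T_w)_{w\in W}$, with
$$T_wT_{w'}=T_{ww'}\ \text{ when lengths add},\qquad (T_s-q_s)(T_s+1)=0,\qquad T_w^*=T_{w^{-1}}.$$
Let $q_w$ be the product of the $q_s$ along a reduced word for $w$, and put $\tau_w=T_w/q_w$. For $J\subset S$, let $\mathcal H_J$ be the span of the $T_w$ with $w\in W_J$.

Let $M$ be an $\mathcal H$-module with a Hermitian form for which the $T_s$ are self-adjoint. On $V(M)=\bigoplus_{x\in X}x\otimes M$, define a Hermitian form by
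$$\langle x\otimes m,\ y\otimes m'\rangle=\langle m,\ \tau_{\delta(x,y)}m'\rangle .\tag{2}$$
The subspaces $V_x=x\otimes M$ form a Markov family: for $a=d\otimes m$, take $a'=c\otimes\tau_{\delta(c,d)}m$.

**Lemma.** *Let $R$ be a spherical residue of type $J$, and let $M'$ be a unitary $\mathcal H_J$-module. Then (2) is positive on $\bigoplus_{x\in R}x\otimes M'$.*

*Proof.* Let $E_{xy}$ be the matrix units of $\mathrm{End}(\ell^2R)$. The map $T_w\mapsto\sum_{\delta(x,y)=w}E_{xy}$ identifies $\mathcal H_J$ with a unital $*$-subalgebra. The Hilbert–Schmidt projection onto this subalgebra is a conditional expectation, so it is completely positive. It sends $E_{xy}$ to $\tau_{\delta(x,y)}/|R|$. The matrix $(E_{xy})_{x,y\in R}$ is positive, hence so is $(\tau_{\delta(x,y)})_{x,y\in R}$. $\square$

Theorem 2.A.2 with $k=0$ now gives the following.

**Corollary.** *For every unitary $\mathcal H$-module, the operator-valued kernel $(x,y)\mapsto\tau_{\delta(x,y)}$ is positive definite on $X$.* $\square$

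**Remark.** The Markov property uses only the braid relations. Taking $X=W$, we see that the complete positivity theorem of [BS94], for self-adjoint contractions satisfying the braid relations, passes from finite Coxeter groups to all Coxeter groups of finite rank.

## 3. Unitarity theorem

We state a condition on compact open subgroups under which their fixed vectors form a Markov family. We then verify it for Kac–Moody groups and for reductive groups.

### 3.A Gated families

**3.A.1.** Let $G$ be a unimodular, totally disconnected, locally compact group acting on a building $X$. The action may permute types.

**Definition.** *A family $(U_c)_{c\in X}$ of compact open subgroups is* gated *if:*

(G1) *$gU_cg^{-1}=U_{gc}$ for all $g$ and $c$;*

(G2) *$U_c\subset U_xU_d$ whenever $c$ lies between $x$ and $d$;*

(G3) *for every spherical residue $R$, some compact subgroup $P_R$ acts transitively on $R$ and contains $U_c$ for all $c\in R$.*

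By (G3), the group $G$ is transitive on chambers. We write $U=U_o$.

**Theorem.** *Let $(U_c)$ be gated. Let $V$ be a smooth representation of $G$, generated by $V^U$ and equipped with an invariant Hermitian form. If the form is positive on $V^U$, then it is positive on $V$.*

*Proof.* Put $V_c=V^{U_c}$, so that $V=V_X$. Let $e_c$ be the operator of averaging over $U_c$. It is a self-adjoint idempotent with image $V_c$.

Suppose that $c$ lies between $x$ and $d$. By (G2), we have $e_xge_d=e_xe_d$ for all $g\in U_c$. Hence $e_xe_ce_d=e_xe_d$. So for $a\in V_d$, the vector $a-e_ca$ is orthogonal to $V_x$. The family $(V_c)$ is therefore Markov.

Let $R$ be a spherical residue, and let $c\in R$. Then $V_R$ is the representation of $P_R$ generated by $V_c$. It is an orthogonal direct sum of isotypic components $\sigma\otimes N_\sigma$. On each component, the form is the tensor product of an invariant inner product on $\sigma$ with a Hermitian form on $N_\sigma$.

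Each $\sigma$ that occurs has a non-zero $U_c$-fixed vector, because $V_R$ is generated by such vectors. The form is positive on $\sigma^{U_c}\otimes N_\sigma\subset V_c$, so it is positive on $N_\sigma$. Thus $V_R$ is positive, and Theorem 2.A.2 applies with $k=0$. $\square$

**3.A.2.** Let $e\in C_c^\infty(G)$ be the idempotent of $U$. Let $\mathcal H(G,U)=eC_c^\infty(G)e$, with the involution $f^*(g)=\overline{f(g^{-1})}$.

**Theorem.** *Let $(U_c)$ be gated. Then $\pi\mapsto\pi^U$ is a bijection between the equivalence classes of unitary representations of $G$ generated by their $U$-fixed vectors and the equivalence classes of unitary $\mathcal H(G,U)$-modules. Moreover $\pi$ is irreducible if and only if $\pi^U$ is.*

*Proof.* Let $M$ be a unitary module. Consider
$$V=C_c^\infty(G)e\otimes_{\mathcal H(G,U)}M,\qquad \langle f\otimes m,\ f'\otimes m'\rangle=\langle m,\ (f^* * f')m'\rangle .$$
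This is a smooth representation with an invariant Hermitian form. It is generated by $V^U=e\otimes M$, which is isometric to $M$. By Theorem 3.A.1 the form is positive. The separated completion of $V$ is a unitary representation $\pi$ with $\pi^U=M$.

In any unitary representation, the same formula gives the inner products of the vectors $\pi(f)m$ with $m\in\pi^U$. This proves uniqueness.

An orthogonal decomposition of $M$ gives one of $\pi$. Conversely, every non-zero direct summand of $\pi$ has non-zero $U$-fixed vectors. This proves the last assertion. $\square$

**Corollary.** *Let $V'$ be an irreducible smooth representation with $0<\dim V'^U<\infty$. Then $V'$ is unitarizable if and only if the module $V'^U$ is unitarizable.*

*Proof.* One direction is clear. For the other, apply the construction above to the simple module $M=V'^U$, and let $V''$ be the quotient of $V$ by the radical of the form.

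A subrepresentation of $V''$ without non-zero $U$-fixed vectors is orthogonal to $M$, hence to $V''$, so it is zero. Any other subrepresentation contains $M$, which generates $V''$. Thus $V''$ is irreducible and carries an invariant inner product. An irreducible smooth representation with non-zero $U$-fixed vectors is determined by its Hecke module, so $V''\cong V'$. $\square$

### 3.B Topological Kac–Moody groups

**3.B.1.** Let $\Lambda$ be an almost split Kac–Moody group over a finite field of characteristic $p$, and let $X$ be its positive building. Let $\overline\Lambda$ be the closure of the image of $\Lambda$ in $\mathrm{Aut}(X)$.

We use the following facts from [Rém04, 1.B]. The action of $\overline\Lambda$ is strongly transitive, and the stabilizers of spherical residues are compact and open. The Iwahori subgroup $B_c=\mathrm{Stab}(c)$ has a unique pro-$p$ Sylow subgroup $\widehat U_c$, which is open. Each $q_s$ is the order of a root group, so it is a power of $p$.

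The stabilizers $P_s$ of the panels of $o$ generate $\overline\Lambda$. In particular, $\overline\Lambda$ is unimodular.

**Proposition.** *The families $(B_c)$ and $(\widehat U_c)$ are gated. Hence Theorem 3.A.2 applies to both.*

*Proof.* Only (G2) needs an argument. Let $c$ lie between $x$ and $d$, and put $Y=\{y\in X:\delta(c,y)=\delta(c,d)\}$.

Each $y\in Y$ satisfies $\delta(x,y)=\delta(x,d)$, so $y=bd$ for some $b\in B_x$. This element $b$ fixes $c$, because a minimal gallery is determined by its ends and its type. Thus $B_x\cap B_c$ is transitive on $Y$. Since $B_cd\subset Y$, we obtain $B_c\subset B_xB_d$.

The cardinality of $Y$ is a power of $p$. So a pro-$p$ Sylow subgroup of $B_x\cap B_c$ is still transitive on $Y$, and it lies in $\widehat U_x\cap\widehat U_c$. It follows that
$$\widehat U_c=(\widehat U_x\cap\widehat U_c)(\widehat U_c\cap B_d).$$
The second factor is a pro-$p$ subgroup of $B_d$, so it lies in $\widehat U_d$. $\square$

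**3.B.2.** Put $B=B_o$. The algebra $\mathcal H(\overline\Lambda,B)$ is the algebra $\mathcal H$ of 2.B. Averaging over $P_s$ corresponds to the idempotent $e_s=(1+T_s)/(1+q_s)$.

**Corollary.** *The irreducible unitary representations of $\overline\Lambda$ with non-zero $B$-fixed vectors correspond bijectively to the irreducible unitary $\mathcal H$-modules. Whether $\overline\Lambda$ has property (T) depends only on $(W,S)$ and the numbers $q_s$.*

*Proof.* The first assertion is Theorem 3.A.2. For the second, put $\Delta=\sum_s(1-e_s)$, and let $\pi$ be a unitary representation. The invariant vectors of $\pi$ form the kernel of $\Delta$ on $\pi^B$. Almost invariant vectors can be averaged over $B$, so $\pi$ has such vectors if and only if $0$ is in the spectrum of $\Delta$ on $\pi^B$.

By Theorem 3.A.2, property (T) therefore fails exactly when, on some unitary $\mathcal H$-module, $0$ is in the spectrum of $\Delta$ without being an eigenvalue. $\square$

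### 3.C Reductive groups

Let $G$ be the group of rational points of a connected reductive group over a non-Archimedean local field, whose valuation has value group $\mathbf Z$. Let $X$ be its reduced Bruhat–Tits building.

For an integer $n\ge0$ and a chamber $c$, let $I_n(c)$ be the Moy–Prasad subgroup $G_{z,n}$, where $z$ is an interior point of $c$. For $n=0$ this is the Iwahori subgroup.

We recall its structure [MP96]. Choose an apartment containing $c$, let $Z$ be the corresponding minimal Levi subgroup, and let $Z_n$ be its $n$-th filtration subgroup. For every choice of positive roots, there is an Iwahori factorization
$$I_n(c)=I_n^-(c)\,Z_n\,I_n^+(c).$$
Here $I_n^\pm(c)$ is generated by the affine root groups $U_{\psi+n}$, where $\psi$ runs over the affine roots that are positive on $c$ and whose gradient has sign $\pm$.

**Proposition.** *For each $n\ge0$, the family $(I_n(c))$ is gated.*

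*Proof.* Condition (G1) is clear, and (G3) holds with $P_R$ the parahoric subgroup of $R$.

For (G2), let $c$ lie between $x$ and $d$, and choose an apartment containing these three chambers. Choose a generic vector from an interior point of $x$ to an interior point of $d$. Call a root positive if it is positive on this vector.

Let $\psi$ be an affine root that is positive on $c$. A minimal gallery crosses each wall at most once, so $\psi$ is positive on $x$ or on $d$. If its gradient is positive, it follows that $\psi$ is positive on $d$. If its gradient is negative, it follows that $\psi$ is positive on $x$. Hence $I_n^-(c)Z_n\subset I_n(x)$ and $I_n^+(c)\subset I_n(d)$. $\square$

Irreducible smooth representations of $G$ are admissible. So Corollary 3.A.2 gives the second theorem of the introduction.

**Remark.** The case $n=0$ contains the Barbasch–Moy theorem. The proof places no restriction on the group, the residual characteristic or the parameters of the Hecke algebra.

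## 4. Property (T)

We apply the local-to-global theorem with index one to the reflection representation of the Hecke algebra.

Throughout this section, $|S|\ge2$, all $m_{st}$ are finite, and every panel has $q+1\ge3$ chambers. Let $N$ be the matrix with diagonal $0$ and off-diagonal entries $2\cos(\pi/m_{st})$. Let $\lambda_1\ge\lambda_2$ be its two largest eigenvalues, and put
$$\theta=\sqrt q+1/\sqrt q>2 .$$
The number $\theta^2=q+2+1/q$ is not an algebraic integer, so $\theta$ is never an eigenvalue of $N$.

### 4.A Maps to hyperbolic spaces

**4.A.1.** We recall the reflection representation [CIK71]. Let $M$ be the complex vector space with basis $(a_s)_{s\in S}$, equipped with the Hermitian form whose Gram matrix is $1-N/\theta$. Put
$$T_sm=qm-(q+1)\langle a_s,m\rangle a_s .$$
These operators are self-adjoint and satisfy the quadratic relation.

For $s\ne t$, the plane spanned by $a_s$ and $a_t$ is positive definite, and both $T_s$ and $T_t$ act by $q$ on its orthogonal complement. On the plane we have $\mathrm{tr}(T_sT_t)=2q\cos(2\pi/m_{st})$, which gives the standard two-dimensional module of the dihedral Hecke algebra. So the braid relations hold, and $M$ is an $\mathcal H$-module. The idempotent $e_s$ acts by $m\mapsto m-\langle a_s,m\rangle a_s$.

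**4.A.2.** If $\lambda_2<\theta<\lambda_1$, then $M$ has index one. The next theorem shows that no further negative direction appears on the building.

**Theorem.** *Assume that $\lambda_2<\theta<\lambda_1$. Then there is an unbounded kernel $K:X\times X\to[1,\infty)$, depending only on the Weyl distance, with the following property. On every finite set of chambers,*
$$K(x,y)=\cosh d\bigl(f(x),f(y)\bigr)$$
*for some map $f$ to a real hyperbolic space.*

*Consequently, a locally compact group that acts continuously on $X$, preserves types and has finitely many orbits of chambers does not have property (T).*

*Proof.* We first show that the space $V(M)$ of 2.B has index one. Let $R$ be a spherical residue of type $J$, and let $M_J$ be the span of the $a_s$ with $s\in J$. The corresponding submatrix of $N$ has all its eigenvalues below $2$, because $W_J$ is finite. So $M_J$ is positive definite.

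Thus $M=M_J\oplus M_J^\perp$ as an $\mathcal H_J$-module, the space $M_J^\perp$ has index one, and $\tau_w$ acts trivially on $M_J^\perp$ for $w\in W_J$. We obtain an orthogonal decomposition
$$V_R=\Bigl(\bigoplus_{x\in R}x\otimes M_J\Bigr)\oplus\Bigl(\bigoplus_{x\in R}x\otimes M_J^\perp\Bigr).$$
The first summand is positive by Lemma 2.B. On the second, the form is pulled back from $M_J^\perp$ by summing the coordinates. So $V_R$ has index one. By Theorem 2.A.2, $V(M)$ has index one.

Let $(v_s)$ be a real eigenvector of $N$ for $\lambda_1$, and put $v=\sum_s v_sa_s$. Then
$$\langle a_s,v\rangle=(1-\lambda_1/\theta)\,v_s .$$
Hence $\langle v,v\rangle<0$, and we normalize so that $\langle v,v\rangle=-1$. Define
$$K(x,y)=-\langle x\otimes v,\ y\otimes v\rangle=-\langle v,\tau_{\delta(x,y)}v\rangle .$$
This kernel is real. If $x$ and $y$ are distinct and $s$-adjacent, then
$$K(x,y)=1+(1+1/q)\langle a_s,v\rangle^2>0 .$$

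Take a finite set of chambers, and enlarge it to a finite gallery-connected set. The real span of the corresponding vectors $x\otimes v$ has index one. Modulo its radical it is a Minkowski space, and these vectors lie on the hyperboloid of vectors of square $-1$. Adjacent chambers give points on the same sheet, so all the points lie on one sheet. This provides the map $f$, and shows that $K\ge1$.

Next we prove that $K$ is unbounded. Let $w$ be the Weyl distance from $o$ to the nearest chamber of a panel of type $s$. The average of $\tau_{\delta(o,y)}$ over this panel is
$$\frac{\tau_w+q\,\tau_{ws}}{q+1}=\tau_we_s=\tau_{ws}e_s .$$
So averaging over $s$-panels replaces the function $y\mapsto\tau_{\delta(o,y)}$ by $y\mapsto\tau_{\delta(o,y)}e_s$. We also have
$$\frac1{|S|}\sum_se_sv=\kappa v,\qquad \kappa=1+\frac{\lambda_1/\theta-1}{|S|}>1 .$$
Therefore $K(o,\cdot)$ is a non-zero eigenfunction of an averaging operator, with eigenvalue $\kappa>1$. It cannot be bounded.

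Finally, let $G$ be a group as in the statement. The function $\operatorname{arccosh}K$ is an invariant pseudo-metric, bounded on pairs of adjacent chambers. Since $G$ has finitely many orbits, $K(o,\cdot)$ is unbounded on $Go$.

On real hyperbolic spaces, the kernel $\log\cosh d$ is conditionally of negative type ([FH74]; see [BHV08, 2.11]). So $g\mapsto\log K(o,go)$ is an unbounded continuous function on $G$ that is conditionally of negative type. This excludes property (T) [BHV08, 2.10 and 2.12]. $\square$

### 4.B The threshold

**Theorem.** *Let $\Lambda$ be a split Kac–Moody group over $\mathbf F_q$, with all $m_{st}$ finite.*

(i) *If $\lambda_1<\theta$, then $\overline\Lambda$ has property (T). So does $\Lambda$ if $q\ge|S|$.*

(ii) *If $\lambda_2<\theta<\lambda_1$, then neither $\overline\Lambda$ nor $\Lambda$ has property (T).*

*Proof.* Both groups are transitive on chambers, so (ii) follows from Theorem 4.A.2.

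For (i) we use Kassabov's theorem [Kas11, Theorem 1.2]. Let $(F_s)$ be finitely many closed subspaces of a Hilbert space. Consider the matrix with diagonal $1$ and off-diagonal entries $-\cos\angle(F_s,F_t)$, where angles are measured modulo intersections. If this matrix is positive definite, then the distance from any vector to $\bigcap_sF_s$ is at most a constant times its largest distance to the $F_s$.

Let $\pi$ be a unitary representation with almost invariant vectors. Inside $\pi^B$, take $F_s=\pi^{P_s}$. The two-dimensional simple modules of $\mathcal H_{\{s,t\}}$ satisfy $\mathrm{tr}(T_sT_t)=2q\cos(2j\pi/m_{st})$, with $0<j<m_{st}/2$. Hence
$$\cos\angle(F_s,F_t)\le 2\cos(\pi/m_{st})/\theta .$$
Since $\lambda_1<\theta$, the matrix in Kassabov's theorem is positive definite. So $\bigcap_sF_s\ne0$, and $\pi$ has a non-zero invariant vector.

If $q\ge|S|$, then $\Lambda$ modulo its finite centre is a lattice in the product of its two topological completions (see [Rém04, 1.C] and [CR09]). It therefore inherits property (T). $\square$

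**Examples.** 1) Suppose that the Gram form of $W$ has at most one negative eigenvalue, as it does for all diagrams of hyperbolic type. Then $\lambda_2\le2<\theta$, so the theorem decides property (T) for $\overline\Lambda$ over every finite field. For the Fuchsian triangle types $(4,4,4)$ and $(6,6,6)$, property (T) holds exactly for $q\ge7$ and $q\ge11$ respectively.

2) For the complete graph on $n\ge4$ vertices with simple edges, we have $\lambda_1=n-1$ and $\lambda_2=-1$. So each of $\Lambda$ and $\overline\Lambda$ has property (T) if and only if $q\ge(n-1)^2-2$.

3) Take $n=4$ and $q=5$ in the previous example, with $\Lambda$ simply connected. Modulo its centre, $\Lambda$ is finitely presented [AM97] and simple [CR09]. It does not have property (T), although all its proper standard Levi subgroups do.

**Remark.** We do not decide property (T) when $\lambda_2>\theta$. By Corollary 3.B.2, the answer in that range is still determined by the Coxeter diagram and $q$.

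**Question.** *Does property (T) fail whenever $\lambda_1>\theta$?*

## References

[AB08] P. Abramenko, K. Brown, *Buildings: theory and applications*, Grad. Texts in Math. 248, Springer, 2008.

[AM97] P. Abramenko, B. Mühlherr, Présentations de certaines BN-paires jumelées comme sommes amalgamées, *C. R. Acad. Sci. Paris* 325 (1997).

[BC13] D. Barbasch, D. Ciubotaru, Unitary equivalences for reductive $p$-adic groups, *Amer. J. Math.* 135 (2013).

[BHV08] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's property (T)*, Cambridge University Press, 2008.

[BM89] D. Barbasch, A. Moy, A unitarity criterion for $p$-adic groups, *Invent. Math.* 98 (1989).

[BM93] D. Barbasch, A. Moy, Reduction to real infinitesimal character in affine Hecke algebras, *J. Amer. Math. Soc.* 6 (1993).

[Bor76] A. Borel, Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup, *Invent. Math.* 35 (1976).

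[Bou68] N. Bourbaki, *Groupes et algèbres de Lie*, Chapitres IV–VI, Hermann, 1968.

[Boż89] M. Bożejko, Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality, *Studia Math.* 95 (1989).

[Bri98] B. Brink, The set of dominance-minimal roots, *J. Algebra* 206 (1998).

[BS94] M. Bożejko, R. Speicher, Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces, *Math. Ann.* 300 (1994).

[CIK71] C. Curtis, N. Iwahori, R. Kilmoyer, Hecke algebras and characters of parabolic type of finite groups with $(B,N)$-pairs, *Publ. Math. IHÉS* 40 (1971).

[CR09] P.-E. Caprace, B. Rémy, Simplicity and superrigidity of twin building lattices, *Invent. Math.* 176 (2009).

[DJ02] J. Dymara, T. Januszkiewicz, Cohomology of buildings and their automorphism groups, *Invent. Math.* 150 (2002).

[EJ10] M. Ershov, A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, *Invent. Math.* 179 (2010).

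[FH74] J. Faraut, K. Harzallah, Distances hilbertiennes invariantes sur un espace homogène, *Ann. Inst. Fourier* 24 (1974).

[Kas11] M. Kassabov, Subspace arrangements and property T, *Groups Geom. Dyn.* 5 (2011).

[MP96] A. Moy, G. Prasad, Jacquet functors and unrefined minimal $K$-types, *Comment. Math. Helv.* 71 (1996).

[MS10] R. Meyer, M. Solleveld, Resolutions for representations of reductive $p$-adic groups via their buildings, *J. reine angew. Math.* 647 (2010).

[Rém04] B. Rémy, Topological simplicity, commensurator super-rigidity and non-linearities of Kac–Moody groups, with an appendix by P. Bonvin, *Geom. Funct. Anal.* 14 (2004).

[SS97] P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat–Tits building, *Publ. Math. IHÉS* 85 (1997).
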